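# The γ-element is a coarse invariant of every countable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the countable groups that have a γ-element by an elementary metric condition on their finite subsets. It follows that the existence of a γ-element is a coarse invariant and is inherited along coarse embeddings, with no assumption on torsion or classifying spaces. It is also equivalent to the existence of an index-one Fredholm module over the reduced group C\*-algebra. The same method shows that K-amenable groups have γ = 1.

## 1. Introduction

Throughout, $G$ is a countable discrete group with a proper left-invariant metric $d$, and $\mathcal EG$ is a second countable, locally compact universal proper $G$-space. Kasparov products are written from left to right.

Let $\Delta\in KK^G(P,\mathbb C)$ be the Dirac morphism of Meyer and Nest [MN]. We say that $G$ *has a γ-element* if there is $\eta\in KK^G(\mathbb C,P)$ with $\Delta\cdot\eta=1_P$. We then put $\gamma=\eta\cdot\Delta$.

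### Previous results

Emerson and Meyer [EM0, EM2] proved that a *torsion-free* group with *finite-dimensional* $BG$ has a γ-element if and only if its coarse co-assembly maps
$$\mu_A^*:\tilde K_{*+1}(\mathfrak c(G,A))\to KX^*(G,A)$$
are bijective. Within that class, having a γ-element is therefore a coarse invariant. For groups with torsion, their criterion needs further finiteness assumptions and uses co-assembly maps equivariant for all finite subgroups, so it is not purely coarse. To my knowledge these are the best results on coarse invariance.

Groups that coarsely embed in Hilbert space have a γ-element [T, EM1], and a-T-menable groups have $\gamma=1$ [HK]. For cocompact $\mathcal EG$, Nishikawa [N] deduces split injectivity of the assembly map from a Fredholm module that is suitably local over $\mathcal EG$ and equals $1$ on all finite subgroups. The recent preprint [O] constructs a torsion-free group with non-injective assembly map, and hence with no γ-element.

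### New results

A *matrix family* on a set $Y$ is a family $(S_x)_{x\in Y}$ of odd self-adjoint operators on a finite-dimensional graded Hilbert space $H$ with $\dim H^+=\dim H^-+1$. Equivalently,
$$S_x=\begin{pmatrix}0&a_x^*\\ a_x&0\end{pmatrix},\qquad a_x:\mathbb C^{N+1}\to\mathbb C^N .$$
No bound on $N$ is imposed.

**Theorem A.** *For every countable group $G$ the following are equivalent.*

* **(a)** *$G$ has a γ-element.*
* **(b)** *Some class in $KK(C_r^*G,\mathbb C)$ pairs to $1$ with $[1]\in K_0(C_r^*G)$.*
* **(c)** *For all $R,\delta>0$ there is $L$ such that every finite $Y\subset G$ carries a matrix family with $\|S_x\|\le1$ and*
$$\|S_x-S_y\|\le\delta\ \text{ if } d(x,y)\le R,\qquad S_x^2+S_y^2\ge\tfrac12\ \text{ if } d(x,y)\ge L.$$
* **(d)** *There are non-decreasing $\rho_\pm:[0,\infty)\to[0,\infty)$, with $\rho_-(t)\to\infty$, such that every finite $Y\subset G$ carries a matrix family with*
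$$\|S_x-S_y\|\le\rho_+(d(x,y)),\qquad S_x^2+S_y^2\ge\rho_-(d(x,y)).$$
* **(e)** *There are a separable, nuclear, proper $G$-algebra $Q$ and classes $\eta\in KK^G(\mathbb C,Q)$, $\alpha\in KK^G(Q,\mathbb C)$ with $p_{\mathcal EG}^*(\eta\cdot\alpha)=1$ in $RKK^G(\mathcal EG;\mathbb C,\mathbb C)$.*

Condition (e) is the traditional Dirac dual Dirac method. So the traditional and the Meyer–Nest notions of γ-element agree for all countable groups.

**Corollary B.**
1. *If $G$ coarsely embeds in a countable group with a γ-element, then $G$ has a γ-element. In particular, having a γ-element is a coarse invariant of countable groups.*
2. *$G$ has a γ-element if and only if all its finitely generated subgroups do.*

The original co-assembly criterion needs neither torsion-freeness nor equivariance, but it does need a hypothesis such as finite dimension.

**Theorem C.**
1. *Suppose $\mathcal EG$ has a finite-dimensional simplicial model. Then $G$ has a γ-element if and only if the non-equivariant map $\mu^*_{C_0(\mathbb N)}$ is bijective.*
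2. *For any countable $G_0$, the group $G=G_0\times\bigoplus_{\mathbb N}\mathbb Z$ has bijective $\mu_A^*$ for all separable $A$. It has a γ-element only if $G_0$ does.*

Taking for $G_0$ the group of [O] shows that (1) fails without the dimension hypothesis. No proof below depends on [O].

Recall that $G$ is *K-amenable* [C] if the class of the trivial representation lies in the image of $KK(C_r^*G,\mathbb C)\to KK(C^*G,\mathbb C)$. It is well known that $\gamma=1$ implies K-amenability. We prove the converse.

**Theorem D.** *Every countable K-amenable group has a γ-element, and $\gamma=1$. In particular it satisfies the Baum–Connes conjecture with coefficients.*

**Example.** Let $x\mapsto v_x$ be a coarse embedding of $G$ in a complex Hilbert space. For finite $Y$, identify the span of the $v_x$, $x\in Y$, with $\mathbb C^N$. Put $a_x(t,w)=Mw-tv_x$ on $\mathbb C\oplus\mathbb C^N$. Then $\|S_x-S_y\|=\|v_x-v_y\|$, and $S_x^2+S_y^2\ge\frac14\|v_x-v_y\|^2$ for large $M$. So Theorem A recovers the result of [T, EM1], without using [HK].

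### The idea

Replace $S_x$ by $n^{-1/2}\sum_{i=1}^nS_{x,i}$ on the $n$-th graded tensor power of $H$. The index and both inequalities in (d) are preserved, while the squares of the operators become central as $n\to\infty$. The limit algebra is therefore a bundle of Clifford algebras, and the lower bound in (d) makes the action on its base proper.

The asymptotic commutativity of averaged observables is familiar from mean-field theory [RW]. The limit algebra is an analogue of the algebra in [HK]. The use of convexity to handle finite subgroups goes back to Higson [H].

## 2. Tools

Let $\langle\mathcal{CI}\rangle\subset KK^G$ be the localizing subcategory generated by algebras induced from finite subgroups. A *weak equivalence* is a morphism that is invertible over every finite subgroup. We use the following standard facts.

**(K1)** [MN] The morphism $\Delta$ is a weak equivalence, and $P$ and all proper $G$-algebras lie in $\langle\mathcal{CI}\rangle$. For $B\in\langle\mathcal{CI}\rangle$, the map $p^*_{\mathcal EG}:KK^G(B,\mathbb C)\to RKK^G(\mathcal EG;B,\mathbb C)$ is bijective, and $B\rtimes G\to B\rtimes_rG$ is a $KK$-equivalence.

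**(K2)** [MN, §8] Condition (e) implies (a). If γ exists, then $\gamma\otimes1_B=1_B$ for $B\in\langle\mathcal{CI}\rangle$. If $\gamma=1$, then weak equivalences are invertible and the Baum–Connes conjecture with coefficients holds.

**(K3)** [MN, §2.3] An extension of $G\ltimes Z$-algebras with an equivariant, $C_0(Z)$-linear, completely positive contractive (c.p.c.) section gives an exact triangle in $KK^{G\ltimes Z}$.

**(K4)** [K, Lemma 1.4 and its proof] An approximate unit of a separable $G$-algebra can be made asymptotically $G$-invariant by taking convex combinations of its tails.

**(K5)** (Paschke duality, [HR, §8.4].) Every class in $KK(C_r^*G,\mathbb C)$ is represented by a cycle with $H^\pm=\ell^2(G)\otimes\ell^2(\mathbb N)$, a multiple of the regular representation.

We identify $KK^G(\mathbb C,\mathbb C)$ with $KK(C^*G,\mathbb C)$ by descent $j$ followed by the trivial representation.

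Tensor products of Hilbert spaces and modules are graded. Let $X_i,X_i'$ be odd self-adjoint operators on the $i$-th factor of a finite tensor product, and put $X=\sum X_i$, $X'=\sum X'_i$. Odd operators on different factors anticommute, so
$$X^2=\sum X_i^2,\qquad \|X\|^2\le\sum\|X_i\|^2,\qquad [X^2,X']=\sum[X_i^2,X_i'].\tag{1}$$

## 3. From a γ-element to matrices

**Proof of (a)⇒(b).** Consider the composite in $KK$
$$C_r^*G\xrightarrow{j_r(\eta)}P\rtimes_rG\cong P\rtimes G\xrightarrow{j(\Delta)}C^*G\to\mathbb C,$$
which uses (K1) and the trivial representation. By naturality of descent, its pull-back to $C^*G$ is γ. Non-equivariantly $\Delta$ is invertible with inverse $\eta$, so γ has index $1$. ∎

Call an equivariant Hilbert module $\mathcal F$ *mixing* if $\|\langle\xi,g\xi'\rangle\|\to0$ as $g\to\infty$, for all $\xi,\xi'\in\mathcal F$. Checking on rank-one operators gives
$$\|k\,g(k')\|\to0\quad(g\to\infty)\qquad\text{for all }k,k'\in\mathbb K(\mathcal F).\tag{2}$$

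**Lemma 1.** *Let $O$ be a compact metrizable $G$-space. Suppose $(\mathcal F,F)$ is a cycle for $KK^G(\mathbb C,C(O))$ such that $\mathcal F$ is mixing and $F$ has index $1$ at some point $o\in O$. Then (c) holds.*

*Proof.* We may assume $F=F^*$ and $\|F\|\le1$. Fix $R,\delta$. Let $u$ run through an even, asymptotically invariant approximate unit of $\mathbb K(\mathcal F)$, and put $F'=(1-u)F(1-u)$. Then
$$\|g(F')-F'\|\le2\|g(u)-u\|+\|(1-u)(g(F)-F)(1-u)\|\to0 .$$
So for a suitable $u$, the contractions $F_x=x(F')$ satisfy $\|F_x-F_y\|\le\delta$ whenever $d(x,y)\le R$. Each $F_x$ is a compact perturbation of $F$.

Put $k_x=(1-F_x^2)^{1/2}\in\mathbb K(\mathcal F)$. The C\*-identity for the row $(k_x\ \ k_y)$ gives $\|k_x^2+k_y^2\|\le1+\|k_xk_y\|$. By (2) there is $L$ such that $F_x^2+F_y^2\ge\frac34$ whenever $d(x,y)\ge L$.

Now fix a finite set $Y$ and evaluate at $o$. The off-diagonal parts $A_x:H^+\to H^-$ of the $F_x$ are essentially unitary, have index $1$, and agree modulo compacts. So they are compact perturbations of a single co-isometry $v$ with one-dimensional kernel.

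Choose finite-rank projections $p_n\uparrow1$ on $H^+$ whose ranges contain $\ker v$. The $q_n=vp_nv^*$ are projections increasing to $1$, and $\operatorname{rank}p_n=\operatorname{rank}q_n+1$. The operators
$$v+q_n(A_x-v)p_n=q_nA_xp_n\oplus v(1-p_n)$$
converge in norm to $A_x$. Hence, for large $n$, the contractions $a_x=q_nA_xp_n:p_nH^+\to q_nH^-$, $x\in Y$, satisfy (c). ∎

**Proof of (b)⇒(c).** The regular representation is mixing. Apply (K5), and then Lemma 1 with $O$ a point. ∎

**Proof of (c)⇒(d).** For later use we assume only $\|S_x\|\le2$ in (c). Let $L_n\ge n$ correspond to $(R,\delta)=(n,2^{-n})$. Given a finite $Y$, choose the corresponding families $S^{(n)}$ for $1\le n\le m$, where $m\ge\max(1,\operatorname{diam}Y)$.

Put $S_x=\sum_nS_x^{(n)}$ on the tensor product. This is a matrix family, because $\dim H^+-\dim H^-$ is multiplicative. By (1),
$$\|S_x-S_y\|^2\le16\,d(x,y)+1,\qquad S_x^2+S_y^2\ge\tfrac12\,\#\{n:L_n\le d(x,y)\}.$$
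These bounds do not depend on $Y$. ∎

## 4. The limit algebra

Let $Z$ be a second countable locally compact $G$-space, and put $W=Z\times[0,\infty)$, with trivial action on the second factor. A statement about $w=(z,\tau)\in W$ holds *eventually* if, for each compact $K\subset Z$, it holds on $K\times[\tau_K,\infty)$ for some $\tau_K$. A family of operators indexed by $W$ is *null* if, for each $\delta>0$, its norm is eventually at most $\delta$.

**Definition.** A *Clifford family over $Z$* consists of:

* a full, countably generated, graded, equivariant Hilbert $C_0(W)$-module $\mathcal H$;
* odd self-adjoint operators $T_x(w)$ on the fibres $\mathcal H_w$, for $x\in G$, possibly unbounded, with $g(T_x)=T_{gx}$.

Write $R_x=(T_x+i)^{-1}$, $r_x=(1+T_x^2)^{-1}$ and $\beta_{xy}=T_x-T_y$. We require the following for all $x,y,u,v\in G$, with one function $\rho$ tending to infinity.

* **(F0)** $hf(T_x)\in\mathbb K(\mathcal H)$ for $h\in C_0(W)$ and $f\in C_0(\mathbb R)$. The restriction of $\mathcal H$ to $Z\times\{0\}$ is $C_0(Z)$, evenly graded, with its standard action.
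* **(F1)** The $T_x(w)$ have a common domain, and $\|\beta_{xy}\|$ is bounded on compact subsets of $W$. There is a constant $C_{xy}$ with $\|\beta_{xy}\|\le C_{xy}$ eventually.
* **(F2)** Eventually, $\|T_x\xi\|^2+\|T_y\xi\|^2\ge\rho(d(x,y))\|\xi\|^2$ for all $\xi$ in the domain.
* **(F3)** The commutators of $r_x$ and of $\beta_{xy}^2$ with $R_u$ and with $\beta_{uv}$ are null.

**Proposition 2.** *A Clifford family over $Z$ yields a separable, nuclear, proper $G$-algebra $Q$, an extension of separable $G\ltimes Z$-algebras*
$$0\to\mathbb K(\mathcal H)\to E\xrightarrow{\pi}C_0(Z,Q)\to0,\tag{3}$$
*a morphism $\mathrm{ev}:E\to C_0(Z)$, and classes $\eta\in KK^G(\mathbb C,Q)$ and $\tilde\eta\in KK^{G\ltimes Z}(C_0(Z),E)$ such that*
$$\pi_*\tilde\eta=p_Z^*\eta,\qquad \mathrm{ev}_*\tilde\eta=1 .$$
*All these algebras are trivially graded. If $Z$ is proper, then (3) has an equivariant $C_0(Z)$-linear c.p.c. section.*

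*Proof.* **Step 1: the algebra.** Let $\mathfrak M=\prod_w\mathbb B(\mathcal H_w)$ be the C\*-algebra of bounded families. Let $\mathfrak N$ be its closed invariant ideal of null families, and let $\varepsilon\in\mathfrak M$ be the grading operator. By (F1), each $\beta_{xy}$ eventually agrees with a bounded family, so it defines an element of $\mathfrak M/\mathfrak N$.

For $Y\subset G$, define subalgebras $Q_Y\subset C_Y$ of $\mathfrak M/\mathfrak N$ by
$$Q_Y=C^*\big(f(T_x),\ \varepsilon f(T_x):x\in Y,\ f\in C_0(\mathbb R)\big),$$
$$C_Y=C^*\big(1,\varepsilon,R_x,\beta_{xy}:x,y\in Y\big).$$
Put $Q=Q_G$. This is a separable $G$-algebra, and $\varepsilon$ is a multiplier of it. By (F3), the elements $r_x$ and $\beta_{xy}^2$ are central in $C_G$.

**Step 2: irreducible representations.** Let $\sigma$ be an irreducible representation of $C_Y$ that is non-zero on $Q_Y$. Then some $\sigma(R_x)$ is non-zero. The resolvent identity
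$$R_y-R_x=R_y\beta_{xy}R_x\tag{4}$$
shows that $\sigma(R_y)\neq0$ for every $y\in Y$. Hence $\sigma(r_y)$ is a non-zero scalar, and $\sigma(R_y)$ is invertible.

Put $t_y=\sigma(R_y)^{-1}-i$. The relations $R_y^*-R_y=2ir_y$, $\varepsilon R_y\varepsilon=-R_y^*$ and (4) show that $t_y$ is self-adjoint, anticommutes with $\sigma(\varepsilon)$, and satisfies
$$1+t_y^2=\sigma(r_y)^{-1},\qquad t_x-t_y=\sigma(\beta_{xy}).$$
Thus $t_x^2$ and $(t_x-t_y)^2$ are scalars, and so is $t_xt_y+t_yt_x$.

If $Y$ is finite, it follows that $\dim\sigma(C_Y)\le2^{|Y|+1}$. Every irreducible representation of $Q_Y$ is contained in the restriction of such a $\sigma$, so it is finite-dimensional. Hence $Q_Y$ is of type I. Therefore $Q$, the closure of the directed union of these algebras, is nuclear.

Taking $Y=G$, we also see that the central element $r_x$ lies in no primitive ideal of $Q$. So
$$\overline{r_xQ}=Q\qquad\text{for every }x\in G.\tag{5}$$

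**Step 3: properness.** Apply (F2) to vectors in the range of $R_x$. The families $A=T_xR_x=1-iR_x$ and $A'=T_yR_x=A+\beta_{yx}R_x$ then satisfy
$$A^*A+A'^*A'\ge\rho(d(x,y))\,R_x^*R_x\quad\text{in }C_G .$$
For $\sigma$ as in Step 2 we have $\sigma(A)=t_x\sigma(R_x)$ and $\sigma(A')=t_y\sigma(R_x)$. Hence $t_x^2+t_y^2\ge\rho(d(x,y))$.

Write $C^*(r_x:x\in G)=C_0(\Omega)$. This is a central invariant subalgebra of $Q$, and it is non-degenerate by (5). Each of its characters extends to a pure state of $C_G$, to whose GNS representation Step 2 applies. So, as functions on $\Omega$,
$$r_x>0,\qquad r_x^{-1}+r_y^{-1}\ge\rho(d(x,y)).$$
If $K\subset\Omega$ is compact, then $r_e\ge c>0$ on $K$, and hence $r_g\ge c$ on $gK$. So $K\cap gK\ne\emptyset$ forces $\rho(d(e,g))\le2/c$, which holds for only finitely many $g$. Thus $\Omega$ is a proper $G$-space and $Q$ is proper.

**Step 4: the extension.** Put
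$$\mathfrak B=\{b\in\mathfrak M:C_0(W)\,b\subset\mathbb K(\mathcal H)\},\qquad \mathfrak B_0=\overline{C_0(Z)\mathfrak B}.$$
The norm of a null element of $\mathfrak B_0$ vanishes at infinity on $W$. Hence $\mathfrak B_0\cap\mathfrak N=\mathbb K(\mathcal H)$.

By (F0), $Q$ lies in the image of $\mathfrak B$. So multiplication defines an equivariant homomorphism $m:C_0(Z)\otimes Q\to\mathfrak M/\mathfrak N$ with values in the image of $\mathfrak B_0$. Define
$$E=\{(a,b)\in C_0(Z,Q)\oplus\mathfrak B_0:\ m(a)=b+\mathfrak N\},$$
$$\pi(a,b)=a,\qquad \mathrm{ev}(a,b)=b|_{Z\times\{0\}}.$$
This gives (3). The algebra $E$ is separable because its ideal and quotient are.

**Step 5: the classes.** Acting on both components, $\varepsilon$ and $f(T_x)$ are multipliers of $E$. Moreover $hf(T_x)\in E$ for $h\in C_0(Z)$.

The homomorphism $f\mapsto f(T_x)$ is non-degenerate on $Q$ by (5). It is non-degenerate on $\mathbb K(\mathcal H)$ because $r_x$ has dense range in every fibre. It is therefore non-degenerate on $E$. So $\chi=\frac2\pi\arctan$ defines self-adjoint multipliers $F_x=\chi(T_x)$ of $Q$ and $\tilde F_x=\chi(T_x)$ of $E$. They anticommute with $\varepsilon$, and
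$$1-F_x^2\in Q,\qquad C_0(Z)(1-\tilde F_x^2)\subset E.$$

In the strict topology,
$$\chi(T_x)=\frac1\pi\int_1^\infty\big((T_x+is)^{-1}+(T_x-is)^{-1}\big)\,ds.$$
In each fibre, $\|(T_x\pm is)^{-1}-(T_y\pm is)^{-1}\|\le\|\beta_{xy}\|/s^2$. By (F1), $F_x-F_y$ is thus a norm-convergent integral in $Q$. Likewise $h(\tilde F_x-\tilde F_y)\in E$ for $h\in C_c(Z)$, since $\beta_{xy}$ is bounded on $\operatorname{supp}h\times[0,\infty)$.

Grade the Hilbert modules $Q$ and $E$ by left multiplication by $\varepsilon$. Since $g(F_e)=F_g$ and $g(\tilde F_e)=\tilde F_g$, we obtain Kasparov cycles
$$\eta=[Q,F_e],\qquad\tilde\eta=[E,\tilde F_e].$$
By construction $\pi_*\tilde\eta=p_Z^*\eta$. By (F0), $\mathrm{ev}_*\tilde\eta=[C_0(Z),0]=1$.

**Step 6: the section.** As $Q$ is separable and nuclear, its inclusion in $\mathfrak B/(\mathfrak B\cap\mathfrak N)$ has a c.p.c. lift $s:Q\to\mathfrak B$ [CE]. If $Z$ is proper, choose a cut-off function $c\ge0$ on $Z$, so that $\sum_gg(c)=1$ and the sum is locally finite. Put
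$$s'(q)=\sum_g g(c)\;g\big(s(g^{-1}q)\big).$$
This is an equivariant c.p.c. map to $\mathfrak B$. It is still a lift, because only finitely many terms occur over each compact subset of $Z$. The required section sends $a$ to the pair consisting of $a$ and the family $(z,\tau)\mapsto s'(a(z))(z,\tau)$. ∎

## 5. From matrices to a γ-element

**Proposition 3.** *If (d) holds, there is a Clifford family over $Z=\mathcal EG$.*

*Proof.* **The factors.** Exhaust $G$ by finite sets $Y_1\subset Y_2\subset\cdots$. Let $(H_j,S^j)$ be a matrix family on $Y_j$ as in (d), and put $S_x^j=0$ for $x\notin Y_j$. Let $M_j=\max_x\|S^j_x\|$, and choose positive integers $n_j$ with
$$M_j^3\,n_j^{-1/2}\le1/j.\tag{6}$$
Since $\dim H_j^+=\dim H_j^-+1$, there are an even unit vector $\xi_j\in H_j$ and an odd self-adjoint operator $V_j$ such that $V_j^2$ is the projection onto $\xi_j^\perp$.

Let $I=\{(g,j,k):g\in G,\ j\ge1,\ 1\le k\le n_j\}$. Let $\mathbf H$ be the infinite graded tensor product with one factor $H_j$ for each $\iota=(g,j,k)\in I$, taken with respect to the vectors $\xi_j$. Left translation of the index $g$ gives an even unitary action of $G$ on $\mathbf H$ that fixes the vacuum vector.

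**The weights.** Choose continuous $\varphi,\psi:Z\to[0,1]$ whose supports have locally finite families of translates, such that $\sum_gg(\varphi)=1$ and $\psi=1$ wherever $\varphi\ne0$. To obtain them, take a cut-off function $c$ and put $\bar c=\max_gg(c)$. Then normalize $(c-\bar c/2)_+$ to get $\varphi$, and let $\psi=\min(1,2c/\bar c)$.

Put
$$\theta_j(\tau)=(1-|\tau-j-1|)_+,\qquad\kappa_j(\tau)=\min\big(1,(2-|\tau-j-1|)_+\big).$$
For $\iota=(g,j,k)$ and $w=(z,\tau)$ define
$$b_\iota(w)=\big(\varphi(g^{-1}z)\,\theta_j(\tau)/n_j\big)^{1/2},\qquad u_\iota(w)=\psi(g^{-1}z)\,\kappa_j(\tau).$$
These functions have the following properties:

* the family $(u_\iota)$ is locally finite, and every $u_\iota$ vanishes at $\tau=0$;
* if $b_\iota(w)\ne0$, then $u_\iota(w)=1$ and $j>\tau-2$;
* $\sum_\iota b_\iota^2=1$ for $\tau\ge2$.

**The operators.** Let $\mathcal H_w\subset\mathbf H$ be the finite-dimensional tensor product of the factors with $u_\iota(w)>0$, with the vacuum in all other factors. We have $\mathcal H_w\subset\mathcal H_{w'}$ for $w'$ near $w$. So the $\mathcal H_w$ are the fibres of the full equivariant Hilbert module
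$$\mathcal H=\{\xi\in C_0(W,\mathbf H):\xi(w)\in\mathcal H_w\text{ for all }w\}.$$
On $\mathcal H_w$ put
$$T_x(w)=\sum_{\iota=(g,j,k):\ u_\iota(w)>0}\Big(\big(u_\iota(w)^{-1}-1\big)V_j+b_\iota(w)\,S^j_{g^{-1}x}\Big)_\iota ,$$
where the outer subscript indicates the tensor factor. In each summand at least one of the two coefficients vanishes. The formula shows that $g(T_x)=T_{gx}$.

**(F0).** At $\tau=0$ only the vacuum remains. Fix $w_0$. For $w$ near $w_0$, the indices with $u_\iota(w_0)=0$ have $b_\iota(w)=0$. So $\mathcal H_{w_0}$ reduces $T_x(w)$, and the restriction of $T_x(w)$ to it is continuous in $w$.

On $\mathcal H_w\ominus\mathcal H_{w_0}$, (1) bounds $T_x(w)^2$ below by the minimum of $(u_\iota(w)^{-1}-1)^2$ over those indices. This minimum tends to infinity as $w\to w_0$. Hence, for $f\in C_0(\mathbb R)$, the operator $f(T_x(w))$, extended by zero, is a norm-continuous function $W\to\mathbb K(\mathbf H)$. A partition of unity now gives (F0).

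**(F1) and (F2).** The operator $\beta_{xy}$ is a locally finite sum of terms of bounded norm, so it is locally bounded. Fix $x,y$ and a compact $K\subset Z$. Only finitely many $g$ have $\varphi(g^{-1}z)\neq0$ for some $z\in K$. So for $z\in K$ and large $\tau$, every index with $b_\iota\ne0$ has $g^{-1}x,g^{-1}y\in Y_j$. By (1), (d) and left invariance of the metric,
$$\|\beta_{xy}\|^2\le\sum_\iota b_\iota^2\,\rho_+(d(x,y))^2=\rho_+(d(x,y))^2,$$
$$T_x^2+T_y^2\ge\sum_\iota b_\iota^2\,\rho_-(d(x,y))=\rho_-(d(x,y)).$$

**(F3).** Let each of $X,X'$ be some $T_x$ or some $\beta_{xy}$. If $b_\iota=0$, then $X_\iota$ and $X'_\iota$ are multiples of $V_j$ and commute. Otherwise both have norm at most $2b_\iota M_j$. Since $b_\iota\le n_j^{-1/2}$, (1) and (6) give, for $\tau>2$,
$$\|[X^2,X']\|\le16\sum_\iota b_\iota^3M_j^3\le\frac{16}{\tau-2}.$$
The identity $[A^{-1},B]=-A^{-1}[A,B]A^{-1}$, applied with $A=1+T_x^2$ and $A=T_u+i$, yields (F3). ∎

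**Proof of (d)⇒(e).** Apply Propositions 3 and 2 with $Z=\mathcal EG$. The ideal $\mathbb K(\mathcal H)$ is equivariantly Morita equivalent to $C_0(Z\times[0,\infty))$, which is contractible as a $G\ltimes Z$-algebra. By (K3), $[\pi]$ is invertible in $KK^{G\ltimes Z}$. Put
$$\alpha'=[\pi]^{-1}\cdot[\mathrm{ev}]\in RKK^G(Z;Q,\mathbb C).$$
Then $p_Z^*\eta\cdot\alpha'=\mathrm{ev}_*\tilde\eta=1$. Since $Q$ is proper, (K1) provides $\alpha\in KK^G(Q,\mathbb C)$ with $p_Z^*\alpha=\alpha'$. Hence $p_Z^*(\eta\cdot\alpha)=1$. ∎

The implication (e)⇒(a) is in (K2). This completes the proof of Theorem A.

## 6. Proofs of Corollary B and Theorem C

**Proof of Corollary B.** (1) Let $f:G\to G'$ be a coarse embedding. Matrix families $S'$ on $f(Y)$ as in (d) pull back to families $S_x=S'_{f(x)}$ on $Y$. These satisfy (d) with the composed control functions.

(2) One direction follows from (1). For the other, fix $R,\delta$ and let $\Gamma$ be the subgroup generated by the $R$-ball about $e$. Let $L$ be given by (c) for $\Gamma$ with the restricted metric.

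Split a finite $Y\subset G$ into its intersections $Y_1,\dots,Y_m$ with left cosets of $\Gamma$. Distinct pieces are more than $R$ apart. By translation, each piece carries a family $S_x$ as in (c). After adding identity blocks to the $a_x$, we may assume that all these families act on the same space.

Let $U_k$ be the odd self-adjoint operator associated with the map $\mathbb C^m\to\mathbb C^{m-1}$ that deletes the $k$-th coordinate. Then $U_k^2+U_l^2\ge1$ for $k\neq l$. By (1), the operators $S_x\otimes1+1\otimes U_k$, for $x\in Y_k$, satisfy (c) with norm bound $2$. Section 3 shows that this implies (d). ∎

For Theorem C we use the following results of [EM0, EM2]. The map $\mu_A^*$ is isomorphic to
$$\Delta^*:KK_*^G(\mathbb C,B)\to KK_*^G(P,B)\tag{7}$$
for $B=C_0(G)\otimes A$, and it is bijective if γ exists. If $\mathcal EG$ has a finite-dimensional simplicial model, then $P$ can be taken to be the proper algebra of [KS]. This algebra lies in the triangulated subcategory generated by algebras $C_0(X)$, where $X$ is a countable $G$-set with finite stabilizers.

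**Proof of Theorem C(1).** Assume that $\mu^*_{C_0(\mathbb N)}$ is bijective. The algebras $B$ for which (7) is bijective form a thick subcategory $\mathcal T$, and it contains $C_0(G)\otimes C_0(\mathbb N)$.

Let $O$ be the compact, totally disconnected space of all linear orders on the set $G$, with the left translation action. A finite subgroup $H$ acts freely on $O$. The orders in which $e$ is the least element of $H$ form a clopen fundamental domain. So for $X$ as above, $X\times O\cong G\times U$, where $U$ is second countable, locally compact and totally disconnected.

We have $K_1(C_0(U))=0$, and $K_0(C_0(U))=C_c(U,\mathbb Z)$ is countable and free. By the universal coefficient theorem, $C_0(U)$ is a retract of $C_0(\mathbb N)$ in $KK$. Hence $C_0(X)\otimes C(O)\in\mathcal T$, and therefore $P\otimes C(O)\in\mathcal T$.

Let $\nu:\mathbb C\to C(O)$ be the unit. We obtain $\eta'\in KK^G(\mathbb C,P\otimes C(O))$ with $\Delta\cdot\eta'=1_P\otimes\nu$. Since $\Delta$ is non-equivariantly invertible, the class
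$$\eta'\cdot(\Delta\otimes1)\in KK^G(\mathbb C,C(O))$$
is non-equivariantly equal to $\nu$. So it has index $1$ at every point.

This product is represented on a module $\mathcal F_1\otimes_{P\otimes C(O)}\mathcal F_2$. As $P$ is proper, the module carries a non-degenerate covariant action of $C_0(\mathcal EG)$. For compactly supported vectors, $\langle\xi,g\xi'\rangle=0$ for all but finitely many $g$. So the module is mixing, and Lemma 1 and Theorem A finish the proof. ∎

**Proof of Theorem C(2).** The last assertion follows from Corollary B. Put $\Lambda=\bigoplus_{\mathbb N}\mathbb Z$, $G_n=G_0\times\mathbb Z^n$ and $B=C_0(G)\otimes A$. We claim that $KK^G_*(A',B)=0$ for every $G_0$-algebra $A'$ with trivial $\Lambda$-action.

Consider the algebras $C_0(\Lambda/\mathbb Z^n)$ in $KK^\Lambda$, with the push-forward morphisms between them and to $\mathbb C$. The resulting morphism from their homotopy colimit to $\mathbb C$ is an isomorphism on K-theory, since $\varinjlim\mathbb Z[\Lambda/\mathbb Z^n]=\mathbb Z$. As $\Lambda$ is torsion-free, the universal coefficient theorem shows that it is a weak equivalence. It is invertible because $\gamma=1$ for $\Lambda$ [HK].

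Tensor with $A'$ and use $KK^G(C_0(G/G_n)\otimes A',B)\cong KK^{G_n}(A',B)$. The Milnor sequence [MN, §2] then expresses $KK^G_*(A',B)$ through $\varprojlim$ and $\varprojlim^1$ of the restriction maps
$$KK_*^{G_{n+1}}(A',B)\to KK_*^{G_n}(A',B).$$
A restricted class is fixed by the new central generator $t$, acting on $B$. Write $B=C_0(\mathbb Z)\otimes B'$, where $t$ shifts the first factor and $G_n$ acts on the second. The class $1-t$ is left invertible in
$$KK(C_0(\mathbb Z),C_0(\mathbb Z))=\operatorname{End}_{\mathbb Z}(\mathbb Z[t^{\pm1}]),$$
because it is injective with free cokernel. So all the restriction maps vanish, which proves the claim.

The Dirac morphism of $G$ is the exterior product of those of $G_0$ and $\Lambda$, and the latter is invertible. So the claim applies to both $\mathbb C$ and $P$, and both sides of (7) vanish. ∎

## 7. Proof of Theorem D

Let $G$ be K-amenable. Then (b) holds, so γ exists by Theorem A. We construct a Clifford family over a point.

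By (K5), the class $1\in KK^G(\mathbb C,\mathbb C)$ is represented on a multiple of the regular representation. So there is a cycle $(\mathcal F,F)$ for $KK^G(\mathbb C,C[0,1])$ whose fibre $\mathcal F_0$ is the trivial even representation $\mathbb C$, and whose fibre $\mathcal F_1$ is a multiple of the regular representation. Assume $F=F^*$ and $\|F\|\le1$.

**Step 1: an unbounded representative.** This step follows [BJ]. Replace $F$ by $(1-h)^{1/2}F(1-h)^{1/2}$, where $h\in\mathbb K(\mathcal F)$ is an even, strictly positive contraction. Then $1-F^2\ge h$. So $f\mapsto f(F)$ is a non-degenerate homomorphism $C_0(-1,1)\to\mathbb K(\mathcal F)$.

By (K4) there are even functions $f_n\in C_c(-1,1)$, with values in $[0,1]$ and equal to $1$ on $[-1+\frac1n,1-\frac1n]$, such that $f_n(F)$ is asymptotically invariant. Put $F_n=F(1-f_n(F))$. The operators $g(F_n)-F_n$ are compact and tend to zero. After passing to a subsequence, their norms are summable for every $g$.

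The function $k(t)=t\sum_n(1-f_n(t))$ is continuous and odd on $(-1,1)$, and $|k|\to\infty$ at $\pm1$. So $D=k(F)$ is odd, regular and self-adjoint, with compact resolvent. The partial sums of $\sum F_n$ converge to $D$ in the norm-resolvent sense. Passing to the limit gives
$$D_g:=g(D)=D+b_g,\qquad b_g=\sum_n\big(g(F_n)-F_n\big)\in\mathbb K(\mathcal F).$$

**Step 2: a lower bound on $\mathcal F_1$.** Suppose a unit vector $\xi\in\mathcal F_1$ satisfies $\|D_x\xi\|^2+\|D_y\xi\|^2\le c$, where $c>0$. Let $p$ be the finite-rank spectral projection of $D$ on $\mathcal F_1$ for $[-4\sqrt c,4\sqrt c]$. Then $\xi$ is within $\frac14$ of both $x(p)\xi$ and $y(p)\xi$, so $\|x(p)y(p)\|\ge\frac12$. By (2), this bounds $d(x,y)$ in terms of $c$. Hence there is a function $\rho_1\to\infty$ with
$$\|D_x\xi\|^2+\|D_y\xi\|^2\ge\rho_1(d(x,y))\|\xi\|^2\quad\text{on }\mathcal F_1.\tag{8}$$

**Step 3: the family.** For $n\ge1$ let $s_n(\tau)=\min(1,(\tau-n+1)_+)$. Define
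$$\mathcal H_\tau=\bigotimes_{n\ge1}\mathcal F_{s_n(\tau)},\qquad T_x(\tau)=(1+\tau)^{-1/2}\sum_n(D_x)_n .$$
At most $1+\tau$ factors differ from $\mathcal F_0=\mathbb C$, and the first $\lfloor\tau\rfloor$ factors equal $\mathcal F_1$. Over $[0,m]$, the module $\mathcal H$ is the pull-back of the exterior power $\mathcal F^{\otimes m}$ along $(s_1,\dots,s_m)$. It is full, since every $\mathcal F_s$ carries an operator of index $1$.

The graded sum of odd regular self-adjoint operators with compact resolvents is again such an operator [BJ]. This gives (F0). By (1), $\|\beta_{xy}\|\le\|b_x-b_y\|$, which is (F1). By (1) and (8), condition (F2) holds for $\tau\ge1$ with $\rho=\rho_1/3$.

For (F3), fix $\delta>0$ and the finitely many group elements involved. Choose a real even $f\in C_c(\mathbb R)$, supported in $[-l,l]$, such that each $b_x'=f(D)b_xf(D)$ is within $\delta$ of $b_x$. By (1), replacing $b_x$ by $b'_x$ changes $T_x(\tau)$ by at most $\delta$. It therefore changes the commutators in (F3) by $O(\delta)$, uniformly in $\tau$.

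After this replacement, all the operators preserve the tensor products of the spectral subspaces $\{|D|\le l'\}$, for $l'\ge l$. These subspaces are finite-dimensional, and their union is dense. Let each of $X,X'$ be some modified $T_x$ or $\beta_{xy}$. On a single factor, $[X_n^2,X_n']$ vanishes outside $\{|D|\le l\}$. So its norm is $O((1+\tau)^{-3/2})$, uniformly in $n$ and $l'$. By (1),
$$\|[X^2,X']\|=O\big((1+\tau)^{-1/2}\big).$$
As in Proposition 3, the modified commutators in (F3) tend to zero. Since $\delta$ was arbitrary, (F3) holds.

**Step 4: half-exactness.** We use a theorem of Skandalis [S, §3]: if $A$ is separable and $1_A\in KK(A,A)$ is represented on a nuclear bimodule, then $KK(A,-)$ is half-exact for all extensions. A bimodule $H\otimes A$, on which $A$ acts from the left only through a representation on the Hilbert space $H$, is nuclear.

For $A=C^*G$, the class $1_A=j(1)$ is represented on $\mathcal F_1\otimes C^*G$ with the diagonal left action of $G$. Fell's unitary $\delta_g\otimes a\mapsto\delta_g\otimes g^{-1}a$ turns this into the action on $\mathcal F_1$ alone. So $KK(C^*G,-)$ is half-exact.

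**Step 5: conclusion.** Apply Proposition 2 with $Z$ a point, and put $\zeta=(1-\gamma)\cdot\tilde\eta\in KK^G(\mathbb C,E)$. Since $Q$ is proper, (K2) gives
$$\pi_*\zeta=(1-\gamma)\cdot\eta=\eta\cdot\big((1-\gamma)\otimes1_Q\big)=0.$$
The full crossed product of (3) is exact. Its ideal $\mathbb K(\mathcal H)\rtimes G$ is Morita equivalent to the contractible algebra $C_0([0,\infty))\otimes C^*G$. By Step 4, the map
$$KK(C^*G,E\rtimes G)\to KK(C^*G,Q\rtimes G)$$
is injective. Hence $j(\zeta)=0$.

Applying $\mathrm{ev}$ gives $j(1-\gamma)=0$. Composing with the trivial representation gives $\gamma=1$ in $KK^G(\mathbb C,\mathbb C)$. The Baum–Connes conjecture with coefficients follows by (K2). ∎
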